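\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman{*}), ref=(\roman{*})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\linspan}{span}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cut}{cut}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Coarse embeddings and separable duals]
{Coarse Lipschitz embeddings into Banach spaces with separable iterated duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

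\begin{abstract}
  We prove that $c_0$, and indeed every separable metric space, has a
  coarse Lipschitz embedding into a separable dual Banach space.
  The target may be chosen so that any prescribed finite number of its
  iterated duals are separable. This answers two questions of Braga,
  Lancien, Petitjean, and Proch\'azka.

  We also find the best constants. The optimal distortion is $2k+1$
  for targets whose dual of order $2k$ is separable, and $2k+2$ if the
  target must in addition be a dual space. No almost square space
  embeds with smaller distortion.
  Uniform embeddings and Lipschitz-free spaces are considered as well.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,d)$ be a metric space and let $X$ be a Banach space.
The iterated duals of $X$ are $X^{(0)}=X$ and $X^{(m+1)}=(X^{(m)})^*$.

\begin{defn}
  A map $f:M\to X$ is called
  \begin{enumerate}
  \item a \emph{coarse embedding} if there are non-decreasing functions
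    $\rho_1,\rho_2:[0,\infty)\to[0,\infty)$, with $\rho_1$ unbounded,
    such that for all $x,y\in M$
    \[
      \rho_1(d(x,y))\le\|f(x)-f(y)\|\le\rho_2(d(x,y)).
    \]
  \item a \emph{coarse Lipschitz embedding} if there are $A,B,K>0$ such
    that for all $x,y\in M$
    \begin{equation}\label{eq:cl}
      A\,d(x,y)-K\le\|f(x)-f(y)\|\le B\,d(x,y)+K.
    \end{equation}
    It has \emph{coarse distortion at most $D$} if for each
    $\varepsilon>0$ the constants can be chosen with
    $B/A\le D+\varepsilon$.
  \item a \emph{uniform embedding} if it is injective and both $f$ and
    $f^{-1}$ are uniformly continuous.
  \end{enumerate}
\end{defn}

If \eqref{eq:cl} holds with $K=0$ and $B/A\le D$, then $f$ is a
bi-Lipschitz embedding with \emph{distortion at most $D$}.
Aharoni \cite{Ah} proved that all separable metric spaces have
bi-Lipschitz embeddings into $c_0$, and Kalton and Lancien \cite{KL}
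obtained the optimal distortion $2$. A space which contains $c_0$ in one
of the three senses above therefore contains every separable metric space
in the same sense. The main known restriction on such a space is due to
Kalton \cite{K07}.

\begin{thm}[Kalton]\label{thm:kalton}
  If $c_0$ embeds coarsely or uniformly into $X$, then $X^{(m)}$ is
  non-separable for some $m$.
\end{thm}

For bi-Lipschitz embeddings much more is true. Separable duals have the
Radon--Nikod\'ym property, so by differentiation they contain no
bi-Lipschitz copy of $c_0$ (see \cite[Chapter~7]{BL}). In particular one
can then take $m=2$, although according to the recent preprint \cite{OAI}
the space $X$ need not contain $c_0$ linearly.
Braga, Lancien, Petitjean, and Proch\'azka \cite{BLPP} asked what remains
of this at large distances.

\begin{quest}[\cite{BLPP}]\label{q:main}
  \leavevmode
  \begin{enumerate}
  \item Does $c_0$ have a coarse, or even a coarse Lipschitz, embedding
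    into a separable dual space?
  \item Is there a single $m$ such that $X^{(m)}$ is non-separable
    whenever $c_0$ embeds coarsely into $X$?
  \end{enumerate}
\end{quest}

They showed that a coarse Lipschitz embedding of $c_0$ into a separable
dual $Y^*$ cannot have coarse distortion below $3/2$, that it forces the
Szlenk index of $Y$ to exceed $\omega$, and that a coarse embedding cannot
be weak-to-weak$^*$ sequentially continuous. In the other direction they
embedded Kalton's interlaced graphs, which are the subsets of $c_0$ behind
Theorem~\ref{thm:kalton}, into a separable dual with uniformly bounded
distortion (see also \cite{LPP}). We are not aware of an earlier answer to
either question.

We will show that the answer to (i) is yes and that the answer to (ii) is
no, with the best possible constants. Following Abrahamsen, Langemets, and
Lima \cite{ALL}, a Banach space $Y$ is \emph{almost square} (ASQ) if, given
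unit vectors $x_1,\ldots,x_N$ and $\varepsilon>0$, some unit vector $y$
satisfies $\|x_i\pm y\|\le1+\varepsilon$ for all $i$.
The basic example is $c_0$.

\begin{thm}\label{thm:main}
  Let $k\ge0$ be an integer.
  \begin{enumerate}
  \item There is a Banach space $X$ with $X^{(2k)}$ separable into which
    every separable metric space embeds with coarse distortion at most
    $2k+1$.
  \item There is a dual Banach space $X$ with $X^{(2k)}$ separable into
    which every separable metric space embeds with coarse distortion at
    most $2k+2$.
  \item If $X^{(2k)}$ is separable and some ASQ space embeds into $X$ with
    coarse distortion at most $D$, then $D\ge2k+1$. If $X$ is also a dual
    space, then $D\ge 2k+2$.
  \end{enumerate}
\end{thm}

For $c_0$ itself we can treat duals of odd order too.

\begin{thm}\label{thm:c0}
  Let $m\ge0$. The least coarse distortion of an embedding of $c_0$ into a
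  Banach space $X$ with $X^{(m)}$ separable is $2\lfloor m/2\rfloor+1$.
  If $X$ is required to be a dual space, it is $2\lfloor m/2\rfloor+2$.
\end{thm}

Our approach has a parallel in Theorem~2.4 and Lemma~2.6 in \cite{ALL}.
There it is shown that one can adjoin to each finite dimensional subspace
$E$ of an ASQ space a direction $y$ with
\begin{equation}\label{eq:square}
  \|x+sy\|\approx\max(\|x\|,|s|),\qquad x\in E,\ s\in\R,
\end{equation}
and that repeating this step produces $c_0$. Seen from $E$, everything that
is added later contributes just one number, its norm. We work in an
arbitrary metric space $M$. We adjoin one square direction, that is, we
pass to pairs $(x,s)$ with the maximum metric, and we use $s$ to record the
size of the part of $x$ which a finite subset of $M$ has not yet captured.
As the finite set grows, $s$ decreases. If the metric is bounded and
integer valued, then $s$ can change only a bounded number of times, and
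sequences with a bounded number of changes are bounded in a space of James
type. Each repetition of the step gives two more separable duals and adds
$2$ to the distortion. This price has to be paid for $c_0$ and hence, by
repeated use of \eqref{eq:square}, for every ASQ space.

The paper is arranged as follows.
Section~\ref{sec:james} contains the linear theory that we need.
In Section~\ref{sec:bounded} we carry out the construction for bounded
integer valued metrics, with constants independent of the diameter.

In Section~\ref{sec:unbounded} these embeddings are glued together, which
gives the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:c0}.
The lower bounds are proved in Section~\ref{sec:asq}.

In Section~\ref{sec:connection} we show that there is no bound on $m$ in
the uniform case of Theorem~\ref{thm:kalton} either
(Theorem~\ref{thm:uniform}), and that the Lipschitz-free space over a
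separable uniformly discrete space is isomorphic to a subspace of a
separable dual (Theorem~\ref{thm:free}).

All Banach spaces are real, $B_X$ is the closed unit ball of $X$, and a
dual space is a space isometric to a dual. We write $u_+=\max(u,0)$, and
$P_nx=(x_1,\ldots,x_n,0,\ldots)$ for a sequence $x$.
Unexplained terminology can be found in \cite{LT}.

\section{James sums}\label{sec:james}
The spaces in this section go back to James \cite{Ja} and Lindenstrauss
\cite{Li71}. We use them in the form given by Bellenot \cite{Be}.

Let $E_1\subset E_2\subset\cdots$ be finite dimensional subspaces of a
Banach space $Z$ and let $1<p<\infty$. For $x=(x_n)\in\prod_{n\ge1}E_n$ put
$x_0=0$ and
\begin{equation}\label{eq:var}
  \|x\|_V=\sup\Big\{\Big(\sum_{i=1}^r\|x_{q_i}-x_{q_{i-1}}\|^p\Big)^{1/p}:
  0\le q_0<q_1<\cdots<q_r\Big\}.
\end{equation}
Note that $\sup_n\|x_n\|\le\|x\|_V$. Let $V$ be the Banach space of all $x$
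with $\|x\|_V<\infty$, and let $V_0$ be the closed subspace of sequences
tending to zero. The next lemma is known, and we recall its proof.

\begin{lem}\label{lem:james}
  The space $V$ can be identified isomorphically with $V_0^{**}$ in such a
  way that the coordinate maps $V\to E_n$ are weak$^*$ continuous.
  If $Z^{(m)}$ is separable, then so are $V^{(m)}$ and $V_0^{(m+2)}$.
\end{lem}

\begin{proof}
  For $x\in V$ let $\tau_j(x)$ be the supremum in \eqref{eq:var} restricted
  to $q_0>j$. Then $\tau_j(x)\to0$, since otherwise we could concatenate
  sets of indices to get $\|x\|_V=\infty$. In particular $(x_n)$ converges.
  We have
  \[
    \|P_jx\|_V^p\le2\|x\|_V^p,\qquad
    \|x-P_jx\|_V^p\le\sup_{n>j}\|x_n\|^p+\tau_j(x)^p,
  \]
  so the coordinates form a finite dimensional decomposition of $V_0$.
  If $u_1,\ldots,u_r$ are disjointly supported, then at most two of them
  contribute to any one increment of their sum. Hence
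  $\|\sum u_j\|_V^p\le2^{p-1}\sum\|u_j\|_V^p$. Bounded block sequences are
  therefore weakly null, and the decomposition is shrinking.
  It follows that $V_0^{**}$ is the space of all $x\in\prod E_n$ with
  $\sup_j\|P_jx\|_V<\infty$ (cf.\ \cite[Proposition~1.b.2]{LT}), and this
  space is $V$. The coordinates are weak$^*$ continuous and the canonical
  embedding of $V_0$ is the inclusion.

  Let $Y$ be the closure of $\bigcup E_n$. The operator $L:V\to Y$ given by
  $Lx=\lim x_n$ has norm at most one and kernel $V_0$. It is a quotient
  map, because $e\in E_n$ has the preimage $(0,\ldots,0,e,e,\ldots)$ of
  norm $\|e\|$. Thus $V_0^{**}/V_0\simeq Y$, so $V_0^{**}$ and $V_0^*$ are
  separable. From $V_0^{***}=V_0^*\oplus V_0^\perp$ we get
  \[
    V_0^{(j+2)}\simeq V_0^{(j)}\oplus Y^{(j)},\qquad j\ge1.
  \]
  If $Z^{(m)}$ is separable, then $Y^{(j)}$ is separable for all $j\le m$,
  and induction on $j$ completes the proof.
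\end{proof}

\begin{defn}
  A set $A\subset\ell_\infty(\Gamma)$ is \emph{$m$-factorable} if
  $A\subset T(B_Z)$ for some Banach space $Z$ with $Z^{(m)}$ separable and
  some bounded linear operator $T:Z\to\ell_\infty(\Gamma)$.
\end{defn}

There is no restriction on $\|T\|$. Thus bounded countable sets are
$0$-factorable, and bounded subsets of the space $c$ of convergent
sequences are $1$-factorable. By taking direct sums we see that finite
unions and finite products of $m$-factorable sets are $m$-factorable.

\begin{lem}\label{lem:changes}
  Let $A\subset\ell_\infty(\Gamma)$ be $m$-factorable, let
  $A_1,A_2,\ldots$ be finite subsets of $A$, and let $N\in\N$. Let
  $S\subset\ell_\infty(\N\times\Gamma)$ be the set of all
  $(a_n)\in\prod A_n$ such that $a_{n+1}\ne a_n$ for at most $N$ values
  of $n$.
  \begin{enumerate}
  \item There are a dual space $W$ with $W^{(m)}$ separable and a bounded
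    operator $U:W\to\ell_\infty(\N\times\Gamma)$ such that
    $S\subset U(B_W)$ and $w\mapsto\|Uw\|$ is weak$^*$ lower
    semicontinuous.
  \item For each $b\in A$, the set of those sequences in $S$ which are
    eventually equal to $b$ is $(m+2)$-factorable.
  \end{enumerate}
\end{lem}

\begin{proof}
  Take $Z$ and $T$ as in the definition, and for each $a\in A$ fix
  $z(a)\in B_Z$ with $Tz(a)=a$. In (ii) we may assume that $b\in A_1$.
  Form $V$ with $p=2$ and
  $E_n=\linspan\{z(a):a\in A_1\cup\cdots\cup A_n\}$, and put
  $U_0x=(Tx_n)_n$. If $(a_n)\in S$, then $(z(a_n))_n$ is a preimage of
  $(a_n)$ under $U_0$ of norm at most $2\sqrt{N+1}$.

  For (i) let $W$ be $V$ with the norm of $V_0^{**}$, and let $U$ be a
  large multiple of $U_0$. The function $\|U_0x\|=\sup_n\|Tx_n\|$ is a
  supremum of weak$^*$ continuous functions.
  In (ii) the preimages lie in $V_0+\R\,(z(b),z(b),\ldots)$, whose dual of
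  order $m+2$ is separable.
\end{proof}

\section{Bounded metric spaces}\label{sec:bounded}
In this section $R\ge1$ is an integer and $M$ is a countable metric space
whose distances belong to $I=\{0,1,\ldots,R\}$. We give $M\times I$ the
metric
\[
  d_\infty\big((x,s),(y,s')\big)=\max(d(x,y),|s-s'|),
\]
which is the metric counterpart of \eqref{eq:square}.
Let $\Lambda$ be the finite set $\frac12\mathbb Z\cap[-R,R]$.

\begin{defn}
  A \emph{clock} on $M$ is a sequence $t_0\ge t_1\ge\cdots$ of
  $1$-Lipschitz functions $t_n:M\to I$ such that $t_0=R$ and, for each
  $x\in M$, $t_n(x)=0$ for all large $n$.

  Let $m\ge0$ and $C>0$. An \emph{$(m,C)$-scheme} on $M$ consists of a
  clock and a map
  $H:M\times I\to\Lambda^\Gamma\subset\ell_\infty(\Gamma)$, for some set
  $\Gamma$, such that
  \begin{enumerate}[label=(S\arabic*), ref=(S\arabic*)]
  \item\label{S1} $H$ is $1$-Lipschitz.
  \item\label{S2} $C\|H(x,s)-H(y,s')\|\ge d(x,y)-s-s'$ for all
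    $(x,s),(y,s')\in M\times I$.
  \item\label{S3} the set $\{H(x,t_n(x)):x\in M\}$ is finite for each
    $n\ge1$.
  \item\label{S4} the set $\{\theta\circ H(x,s):(x,s)\in M\times I\}$ is
    $m$-factorable for each function $\theta:\Lambda\to\R$.
  \end{enumerate}
\end{defn}

One should think of $H(x,s)$ as the point $x$ with all details of size at
most $s$ erased. The model is the following example, which uses the same
truncation as Lindenstrauss' retraction of $\ell_\infty$ onto $c_0$
\cite{Li64}. Let $G$ be the set of integer valued sequences in $c_0$.

\begin{exmp}\label{ex:grid}
  The space $M=\{x\in G:\|x\|\le R/2\}$ has a $(1,2)$-scheme.

  For $n\ge1$ let $t_n(x)=\|x-P_nx\|$, and put
  \[
    H(x,s)=\big(\tfrac12\sgn(x_i)(|x_i|-s)_+\big)_{i\in\N}.
  \]
  The map $2H$ is $1$-Lipschitz in each variable, which gives \ref{S1}.
  We get \ref{S2} from $\|2H(x,s)-x\|\le s$. The vector $H(x,t_n(x))$ is
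  supported in $\{1,\ldots,n\}$, so \ref{S3} holds. Finally, the set in
  \ref{S4} is a bounded subset of $c$.
\end{exmp}

A general metric space has no coordinates to truncate, but we can erase
details by passing to a quotient. As in \cite{Ah} and \cite{KL}, the norm
of the tail is replaced by the distance to a finite set.

\begin{prop}\label{prop:base}
  Every $M$ as above has a $(0,2)$-scheme.
\end{prop}

\begin{proof}
  Write $M=\{v_1,v_2,\ldots\}$, with repetitions allowed, and let
  $t_n(x)=\min_{i\le n}d(x,v_i)$ for $n\ge1$. Together with $t_0=R$ this is
  a clock. For $n\ge1$ we say that $(x,s)$ and $(y,s)$ are
  \emph{$n$-linked} if
  \[
    d(x,v_i)=d(y,v_i)\ \text{ for all } i\le n
    \qquad\text{and}\qquad s=t_n(x)=t_n(y).
  \]
  Consider finite chains in $M\times I$ in which every step is either a
  \emph{move} between two arbitrary points, which costs their
  $d_\infty$-distance, or a \emph{link} between two points that are
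  $n$-linked for some specified $n$, which costs nothing.
  Let $\rho(a,b)$ be the least cost of a chain from $a$ to $b$.
  Then $\rho$ is an integer valued pseudometric with $\rho\le d_\infty$.
  We claim that
  \begin{equation}\label{eq:rho}
    2\rho\big((x,s),(y,s')\big)\ge d(x,y)-s-s'.
  \end{equation}

  A chain from $(x,s)$ to $(y,s')$ without links costs at least $d(x,y)$.
  In any other chain choose a link whose index $n$ is minimal. Let $(z,r)$
  be one of its ends, and choose $i\le n$ with $d(z,v_i)=r$. Let $c_1$ and
  $c_2$ be the costs of the parts of the chain before and after this link.
  By minimality of $n$, no link of the chain changes the distance from the
  first coordinate to $v_i$. Hence
  \[
    d(x,v_i)\le r+c_1,\qquad d(y,v_i)\le r+c_2.
  \]
  No link changes the second coordinate, so $r\le s+c_1$ and
  $r\le s'+c_2$. Altogether $d(x,y)\le s+s'+2(c_1+c_2)$, which proves
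  \eqref{eq:rho}.

  Let $\Gamma=M\times I$ and $H(a)=(\rho(a,b))_{b\in\Gamma}$. Then
  $\|H(a)-H(b)\|=\rho(a,b)$, so \ref{S1} and \ref{S2} hold. Since links are
  free, $H(x,t_n(x))$ depends only on $(d(x,v_i))_{i\le n}\in I^n$, and we
  get \ref{S3}. The set in \ref{S4} is bounded and countable.
\end{proof}

Next we need a way of making a coordinate eventually constant without
increasing its Lipschitz constant. For $u,\alpha\in\Lambda$ and
$0\le g\in\Lambda$ let
\[
  \cut(u;\alpha,g)=\max\big(\alpha-g,\min(u,\alpha+g)\big).
\]
This number lies between $u$ and $\alpha$ and belongs to $\Lambda$.
It equals $\alpha$ if $g=0$, and it is a $1$-Lipschitz function of $(u,g)$
for the maximum metric.

\begin{lem}\label{lem:cut}
  Let $u,u',g,g'\in\Lambda$ with $g,g'\ge0$. There is $\alpha\in\Lambda$
  such that
  \[
    |\cut(u;\alpha,g)-\cut(u';\alpha,g')|\ge\min(|u-u'|,g+g').
  \]
\end{lem}

\begin{proof}
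  By symmetry we may assume that $u\ge u'$. With $\alpha=\min(u,u'+g')$ we
  have $\cut(u';\alpha,g')=u'$ and $\cut(u;\alpha,g)=\min(u,u'+g+g')$.
\end{proof}

The following proposition is the main step.

\begin{prop}\label{prop:step}
  Assume that $M$ has an $(m,C)$-scheme. Then
  \begin{enumerate}
  \item $M$ has an $(m+2,C+2)$-scheme.
  \item there is a map $F$ from $M$ onto an $(m+2)$-factorable set such
    that
    \[
      \frac{d(x,y)}{C+1}\le\|F(x)-F(y)\|\le d(x,y),\qquad x,y\in M.
    \]
  \end{enumerate}
\end{prop}

\begin{proof}
  Let $(t_n)$ and $H$ be the given scheme and let
  $\Gamma'=\N\times\Lambda\times\Gamma$. Define $H'$ on $M\times I$ and $F$
  on $M$, both with values in $\Lambda^{\Gamma'}$, by
  \begin{align*}
    H'(x,s)(n,\alpha,\gamma)
    &=\cut\big(H(x,t_n(x))(\gamma);\alpha,\tfrac12(t_{n-1}(x)-s)_+\big),\\
    F(x)(n,\alpha,\gamma)
    &=\cut\big(H(x,t_n(x))(\gamma);\alpha,t_{n-1}(x)\big).
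  \end{align*}
  We show that $H'$, with the same clock, and $F$ are as required.
  The first and last arguments of $\cut$ are $1$-Lipschitz functions of
  $(x,s)$, so $H'$ and $F$ are $1$-Lipschitz.

  \emph{The lower estimates.}
  Fix $x,y\in M$ and put $\sigma_n=t_n(x)+t_n(y)$. Let $s,s'\in I$ be such
  that
  \[
    \kappa=\frac{d(x,y)-s-s'}{C+2}>0.
  \]
  Let $n$ be the first index with $\sigma_n\le s+s'+2\kappa$. We have
  $n\ge1$, because $s+s'+2\kappa<d(x,y)<\sigma_0$. By the choice of $n$,
  \[
    \tfrac12(t_{n-1}(x)-s)_++\tfrac12(t_{n-1}(y)-s')_+
    \ge\tfrac12(\sigma_{n-1}-s-s')>\kappa,
  \]
  and by \ref{S2},
  \[
    \|H(x,t_n(x))-H(y,t_n(y))\|\ge\frac{d(x,y)-s-s'-2\kappa}{C}=\kappa.
  \]
  As $\Lambda$ is finite, this norm is attained at some $\gamma\in\Gamma$.
  Lemma~\ref{lem:cut} gives an $\alpha$ such that $H'(x,s)$ and $H'(y,s')$
  differ by at least $\kappa$ at $(n,\alpha,\gamma)$. Thus $H'$ satisfies
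  \ref{S2} with constant $C+2$.

  For $F$ let $\kappa=d(x,y)/(C+1)>0$, and let $n$ be the first index with
  $\sigma_n\le\kappa$. Then $n\ge1$, $t_{n-1}(x)+t_{n-1}(y)>\kappa$, and
  \[
    \|H(x,t_n(x))-H(y,t_n(y))\|\ge\frac{d(x,y)-\kappa}{C}=\kappa.
  \]
  Lemma~\ref{lem:cut} now gives $\|F(x)-F(y)\|\ge\kappa$.

  \emph{Condition \ref{S3}.}
  By the $n$-th row of a vector in $\ell_\infty(\Gamma')$ we mean its
  restriction to $\{n\}\times\Lambda\times\Gamma$. Fix $j\ge1$. If $n>j$,
  then $t_{n-1}(x)\le t_j(x)$, so the $n$-th row of $H'(x,t_j(x))$ is
  $(\alpha,\gamma)\mapsto\alpha$ for every $x$. The first $j$ rows are
  determined by the numbers $t_1(x),\ldots,t_j(x)$ and the vectors
  $H(x,t_n(x))$, $1\le n\le j$. There are only finitely many possibilities
  for these.

  \emph{Factorability.}
  Fix $\theta:\Lambda\to\R$. Let
  $A\subset\ell_\infty(\Lambda\times\Gamma)$ consist of the vectors
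  \[
    (\alpha,\gamma)\mapsto\theta\big(\cut(H(x,r)(\gamma);\alpha,g)\big),
    \qquad (x,r)\in M\times I,\quad 0\le g\in\Lambda.
  \]
  Apply \ref{S4} to the functions $\theta(\cut(\,\cdot\,;\alpha,g))$. It
  shows that $A$ is contained in a finite union, over $g$, of finite
  products, over $\alpha$, of $m$-factorable sets. So $A$ is
  $m$-factorable. Let $A_n$ be the subset obtained by requiring
  $r=t_n(x)$. It is finite by \ref{S3}.

  For fixed $(x,s)$, the $n$-th row of $\theta\circ H'(x,s)$ belongs to
  $A_n$ and depends on $n$ only through the pair $(t_{n-1}(x),t_n(x))$.
  It therefore changes at most $2R$ times. For large $n$ it is the vector
  $b(\alpha,\gamma)=\theta(\alpha)$, which does not depend on $(x,s)$.
  By Lemma~\ref{lem:changes}~(ii), $H'$ satisfies \ref{S4} with $m+2$ in
  place of $m$. The same argument, with $\theta$ the identity, shows that
  $F(M)$ is $(m+2)$-factorable.
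\end{proof}

The norms of the factoring operators depend on $R$. They are made
irrelevant by a renorming of the kind used by Kalton in \cite{K04}.

\begin{prop}\label{prop:embed}
  If $M$ has an $(m,C)$-scheme, then $M$ embeds
  \begin{enumerate}
  \item with distortion at most $C$ into a dual space $W$ with $W^{(m)}$
    separable.
  \item with distortion at most $C+1$ into a Banach space $W$ with
    $W^{(m+2)}$ separable.
  \end{enumerate}
\end{prop}

\begin{proof}
  (i). Let $F(x)=(H(x,t_n(x)))_{n\ge1}\in\ell_\infty(\N\times\Gamma)$.
  This map is $1$-Lipschitz. Taking $n$ with $t_n(x)=t_n(y)=0$ in \ref{S2}
  we get $\|F(x)-F(y)\|\ge d(x,y)/C$. Each sequence $F(x)$ changes at most
  $R$ times. By \ref{S3} and \ref{S4} we may apply
  Lemma~\ref{lem:changes}~(i), and we find $W$, $U$, and points
  $f(x)\in B_W$ with $Uf(x)=F(x)$. The formula
  \[
    |w|=\max\big(\|Uw\|,\tfrac12\|w\|\big)
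  \]
  defines an equivalent norm on $W$. It is weak$^*$ lower semicontinuous,
  so it is a dual norm. For $x\ne y$ we have
  $\frac12\|f(x)-f(y)\|\le1\le d(x,y)$, and hence
  $d(x,y)/C\le|f(x)-f(y)|\le d(x,y)$.

  (ii). Take $F$ from Proposition~\ref{prop:step}~(ii), write
  $F(M)\subset U(B_W)$ with $W^{(m+2)}$ separable, and renorm $W$ by the
  same formula.
\end{proof}

\begin{cor}\label{cor:bounded}
  Let $k\ge0$. Then $M$ embeds with distortion at most $2k+1$ into a Banach
  space $W$ with $W^{(2k)}$ separable, and with distortion at most $2k+2$
  into a dual space $W$ with $W^{(2k)}$ separable. If $M$ is the space in
  Example~\ref{ex:grid}, then $W^{(2k+1)}$ can be taken separable in both
  cases.
\end{cor}

\begin{proof}
  By Propositions~\ref{prop:base} and~\ref{prop:step}~(i), $M$ has a
  $(2j,2j+2)$-scheme for every $j\ge0$. The space in Example~\ref{ex:grid}
  has a $(2j+1,2j+2)$-scheme. Apply Proposition~\ref{prop:embed}~(i) with
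  $j=k$ and, when $k\ge1$, Proposition~\ref{prop:embed}~(ii) with $j=k-1$.
  What remains is distortion $1$ for $k=0$. Here we use the isometry
  $x\mapsto d(x,\cdot)$ into a separable subspace of $\ell_\infty(M)$, or
  the inclusion of $G$ in $c_0$, respectively.
\end{proof}

\section{Unbounded metric spaces}\label{sec:unbounded}
Embeddings of larger and larger balls can be glued together by a method
which goes back to Ribe \cite{Ri}. To keep the constants we move along a
slow spiral, as Ostrovska and Ostrovskii do in \cite{OO}.

\begin{lem}\label{lem:glue}
  Let $M$ be a metric space, $o\in M$, $D\ge1$, and $0<\varepsilon<1$.
  Assume that for each $r\in\N$ there is a $D$-Lipschitz map $f_r$ from $M$
  into a Banach space $W_r$ such that $\|f_r(x)-f_r(y)\|\ge d(x,y)$
  whenever $d(x,o),d(y,o)\le r$. Then there are integers $r_j$ and a map
  $f:M\to(\sum_jW_{r_j})_{\ell_2}$ which has coarse distortion at most $D$
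  and satisfies
  \[
    (1-\varepsilon)d(x,y)\le\|f(x)-f(y)\|\le(D+\varepsilon)d(x,y),
    \qquad x,y\in M.
  \]
\end{lem}

\begin{proof}
  Write $|x|=d(x,o)$. We may assume that $f_r(o)=0$. Let
  $\gamma:[0,\infty)\to\ell_2$ be the curve which runs at unit speed along
  the quarter circles from $e_1$ to $e_2$, from $e_2$ to $e_3$, and so on.
  Put
  \[
    w(u)=(w_j(u))_j=\gamma\big(\tfrac{\varepsilon}{D}\log\log(u+e)\big),
    \qquad u\ge0.
  \]
  Choose $r_j$ such that $w_j(u)=0$ for $u\ge r_j$, and define
  $f(x)=(w_j(|x|)f_{r_j}(x))_j$. If $|y|\le|x|$, then $f(x)-f(y)=a+b$,
  where
  \[
    a_j=w_j(|x|)\big(f_{r_j}(x)-f_{r_j}(y)\big),\qquad
    b_j=\big(w_j(|x|)-w_j(|y|)\big)f_{r_j}(y).
  \]
  We have $\sum_jw_j(|x|)^2=1$, and $|y|\le|x|<r_j$ whenever
  $w_j(|x|)\ne0$. Thus $d(x,y)\le\|a\|\le D\,d(x,y)$. Moreover,
  \[
    \|b\|\le D|y|\,\big\|w(|x|)-w(|y|)\big\|
    \le\min\Big(2D|y|,\frac{\varepsilon\,d(x,y)}{\log(|y|+e)}\Big).
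  \]
  In particular $\|b\|\le\varepsilon\,d(x,y)$. Given $\eta>0$, we use the
  second bound when $|y|\ge e^{1/\eta}$ and the first bound otherwise. This
  gives $\|b\|\le\eta\,d(x,y)+2De^{1/\eta}$, so the coarse distortion is at
  most $D$.
\end{proof}

Note that $(\sum W_j)_{\ell_2}^*=(\sum W_j^*)_{\ell_2}$. So a countable
$\ell_2$-sum of dual spaces is a dual space, and such sums preserve
separability of the dual of any given order.

\begin{proof}[Proof of Theorem~\ref{thm:main}~(i) and (ii)]
  Let $D=2k+1$ in case (i) and $D=2k+2$ in case (ii). First let $(M,d)$ be
  countable with integer distances. Apply Corollary~\ref{cor:bounded} to
  the metrics $\min(d,2r)$ on $M$. After rescaling we get maps $f_r$ as in
  Lemma~\ref{lem:glue}. Hence $M$ embeds with coarse distortion at most $D$
  into a space of the required kind.

  Now let $M$ be a countable dense subset of $C[0,1]$ with the metric
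  $\lceil\|x-y\|\rceil$. A map $C[0,1]\to M$ which moves each point by at
  most $1$ changes distances by at most $3$. So $C[0,1]$ embeds with coarse
  distortion at most $D$ into a space $X$ of the required kind. By the
  Banach--Mazur theorem, every separable metric space is isometric to a
  subset of $C[0,1]$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:c0}]
  Let $k=\lfloor m/2\rfloor$, so that $m\le2k+1$. Truncating all
  coordinates to $[-r,r]$ is a $1$-Lipschitz retraction of $G$ onto
  $\{x\in G:\|x\|\le r\}$. Compose it with the embeddings in the last
  sentence of Corollary~\ref{cor:bounded} and apply Lemma~\ref{lem:glue}.
  This embeds $G$, and every point of $c_0$ is within distance $1$ of $G$.
\end{proof}

\begin{rem}
  For countable spaces with integer distances, such as connected countable
  graphs, Lemma~\ref{lem:glue} gives bi-Lipschitz embeddings with
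  distortion as close as we like to $2k+1$ and $2k+2$, respectively.
\end{rem}

\section{Almost square spaces}\label{sec:asq}
We now turn to the lower bounds. The method of taking limits in successive
biduals and comparing uncountably many of them is Kalton's \cite{K07}.
The exact constants come from using staircases with steps of height two.
For $k=0$ the proof reduces to a counting argument of the kind found in
\cite{BLPP}, and we make no claim to that case.

Fix a free ultrafilter on $\N$. All limits in this section are taken along
it. For a bounded map $g:\N^k\to X$ define
$\partial g:\N^{k-1}\to X^{**}$ by
\[
  \partial g(m_1,\ldots,m_{k-1})=w^*\text{-}\lim_{m_k}g(m_1,\ldots,m_k).
\]
The operation $\partial$ is linear, and $\partial^kg$ is an element of
$X^{(2k)}$.

\begin{lem}\label{lem:limits}
  Let $g:\N^k\to X$ be bounded and let $\varphi:\N^k\to B_{X^*}$. Then
  \[
    \lim_{m_1}\lim_{n_1}\cdots\lim_{m_k}\lim_{n_k}
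    \big\langle\varphi(n_1,\ldots,n_k),g(m_1,\ldots,m_k)\big\rangle
    \le\|\partial^kg\|.
  \]
\end{lem}

\begin{proof}
  This is trivial for $k=0$. For $k\ge1$ let
  $\psi(n_1,\ldots,n_{k-1})\in B_{X^*}$ be the weak$^*$ limit of $\varphi$
  in its last variable. The two innermost limits give
  $\langle\psi(n_1,\ldots,n_{k-1}),\partial g(m_1,\ldots,m_{k-1})\rangle$.
  Regard $\psi$ as a map into $B_{X^{***}}$ and apply the case $k-1$ in the
  space $X^{**}$.
\end{proof}

\begin{prop}\label{prop:lower}
  Let $X^{(2k)}$ be separable. Let $N=2k+1$, or let $X$ be a dual space and
  $N=2k+2$. If $h:G\to X$ satisfies $\|h(x)-h(y)\|\le\omega$ whenever
  $\|x-y\|\le1$, then
  \[
    \inf\{\|h(x)-h(y)\|:x,y\in G,\ \|x-y\|=2N\}\le2\omega.
  \]
\end{prop}

\begin{proof}
  The map $h$ is bounded on bounded subsets of $G$. Let
  $\xi\in\{-1,1\}^\N$, and write $\bar m=(m_1,\ldots,m_k)$ and
  $\bar n=(n_1,\ldots,n_k)$. If $N=2k+1$, put
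  \[
    a_\xi(n_0,\bar n)=2\sum_{j=0}^{k-1}P_{n_j}\xi+P_{n_k}\xi,\qquad
    g_\xi(\bar m)=h\Big(2\sum_{j=1}^kP_{m_j}\xi\Big).
  \]
  If $N=2k+2$, put
  \[
    a_\xi(n_0,\bar n)=2\sum_{j=0}^{k}P_{n_j}\xi,\qquad
    g_\xi(\bar m)=w^*\text{-}\lim_{l}
    h\Big(2\sum_{j=1}^kP_{m_j}\xi+P_l\xi\Big),
  \]
  where the limit is taken in the dual space $X$. Suppose that
  \begin{equation}\label{eq:interlace}
    n_0<m_1<n_1<\cdots<m_k<n_k,
  \end{equation}
  and in the second case that $l>n_k$. On the successive intervals of $\N$
  determined by these indices, $a_\xi(n_0,\bar n)$ minus the argument of
  $h$ equals $\xi,-\xi,\xi,\ldots$, and after the last index it is zero.
  So this difference has norm one. Using weak$^*$ lower semicontinuity of
  the norm in the second case, we get
  \begin{equation}\label{eq:near}
    \|h(a_\xi(n_0,\bar n))-g_\xi(\bar m)\|\le\omega.
  \end{equation}

  Let $\varepsilon>0$. Since $X^{(2k)}$ is separable and there are
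  uncountably many $\xi$, we can find $\xi\ne\eta$ with
  $\|\partial^kg_\xi-\partial^kg_\eta\|<\varepsilon$. Fix $n_0$ with
  $\xi_{n_0}\ne\eta_{n_0}$. For each $\bar n$ let
  $\varphi(\bar n)\in B_{X^*}$ be a norming functional for
  $h(a_\xi(n_0,\bar n))-h(a_\eta(n_0,\bar n))$.

  Denote the infimum in the statement by $\mu$. If \eqref{eq:interlace}
  holds, then $\|a_\xi(n_0,\bar n)-a_\eta(n_0,\bar n)\|=2N$, and
  \eqref{eq:near} yields
  \[
    \big\langle\varphi(\bar n),g_\xi(\bar m)-g_\eta(\bar m)\big\rangle
    \ge\mu-2\omega.
  \]
  The iterated limit in Lemma~\ref{lem:limits} depends only on the indices
  which satisfy \eqref{eq:interlace}. Hence $\mu-2\omega<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(iii)]
  Let $Y$ be ASQ, let $f:Y\to X$ satisfy \eqref{eq:cl}, and let
  $0<\varepsilon<1$. By \cite[Lemma~2.6]{ALL}, which is the iterated form
  of \eqref{eq:square}, there is a linear map $S:c_0\to Y$ with
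  $(1-\varepsilon)\|x\|\le\|Sx\|\le(1+\varepsilon)\|x\|$ for all $x$.
  For $\lambda>0$ apply Proposition~\ref{prop:lower} to
  $h(x)=f(\lambda Sx)$. We obtain
  \[
    2NA\lambda(1-\varepsilon)-K\le2\big(B\lambda(1+\varepsilon)+K\big).
  \]
  Letting $\lambda\to\infty$ and then $\varepsilon\to0$ gives $B/A\ge N$.
\end{proof}

Since $c_0$ is ASQ, the choice $k=\lfloor m/2\rfloor$ also gives the lower
bounds in Theorem~\ref{thm:c0}.

For duals of odd order we have found the best constant for $c_0$, but not
for the class of all separable metric spaces.

\begin{quest}
  Let $m\ge3$ be odd. What is the infimum of the coarse distortions of
  embeddings of $C[0,1]$ into Banach spaces $X$ with $X^{(m)}$ separable?
\end{quest}

By Theorem~\ref{thm:main} it lies between $m$ and $m+2$.

\section{Connection with uniform embeddings and free spaces}
\label{sec:connection}
The embeddings in Theorem~\ref{thm:main} are not continuous. If we give up
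the exact constants, then Example~\ref{ex:grid} has a continuous version.
Related uniformly continuous maps, in the form of sections of quotient
maps, were constructed by Kalton in \cite{K04}.

For $x\in B_{c_0}$ let $t_{-1}(x)=t_0(x)=\|x\|$ and $t_n(x)=\|x-P_nx\|$.
For $n\ge0$ define $y_n(x)\in B_{c_0}$ by
\[
  y_n(x)_i=\sgn(x_i)
  \min\big(\tfrac12|x_i|,\ (|x_i|-t_n(x))_+,\ t_{n-1}(x)\big).
\]
Then $y_0(x)=0$, $y_n(x)\in P_n(B_{c_0})$, and $\|y_n(x)\|\le t_{n-1}(x)$.

\begin{lem}\label{lem:cont}
  For $x,x'\in B_{c_0}$ we have $\sum_{n\ge1}\|y_n(x)-y_{n-1}(x)\|\le2$ and
  \[
    \tfrac14\|x-x'\|\le\sup_n\|y_n(x)-y_n(x')\|\le2\|x-x'\|.
  \]
\end{lem}

\begin{proof}
  The $n$-th term of the sum is at most $t_{n-2}(x)-t_n(x)$, which gives
  the first claim. The minimum in the definition is a $2$-Lipschitz
  function of $x$, and $y_n(x)_i$ lies between $0$ and $x_i/2$. These two
  facts give the upper estimate at coordinates where $x_i$ and $x_i'$ have
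  the same sign and different signs, respectively.

  Let $x\ne x'$ and choose $i$ with $|x_i-x_i'|=\|x-x'\|$. We may assume
  that $|x_i|\ge|x_i'|$. If $n$ is the first index with
  $t_n(x)\le|x_i|/2$, then $y_n(x)_i=x_i/2$. As $y_n(x')_i$ lies between
  $0$ and $x_i'/2$, the two numbers differ by at least $|x_i-x_i'|/4$.
\end{proof}

\begin{thm}\label{thm:uniform}
  For every $m$ there is a Banach space $X$ with $X^{(m)}$ separable into
  which every separable metric space embeds uniformly.
\end{thm}

\begin{proof}
  By Aharoni's theorem, applied to the metric $\min(d,1)$, it suffices to
  embed $B_{c_0}$. For odd $m$ we construct by induction a space $X$ with
  $X^{(m)}$ separable and a map $f:B_{c_0}\to X$ such that $f(0)=0$, each
  $E_n=\linspan f(P_n(B_{c_0}))$ is finite dimensional, and
  \[
    A\|x-x'\|\le\|f(x)-f(x')\|\le B\|x-x'\|^\beta
  \]
  for some $A,B>0$ and $0<\beta\le1$. For $m=1$ take the inclusion into
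  $c_0$.

  Given $X$ and $f$, form $V_0$ from the spaces $E_n$ with $p=2/\beta$.
  Then $V_0^{(m+2)}$ is separable by Lemma~\ref{lem:james}. Put
  $F(x)=(f(y_n(x)))_{n\ge1}$. Let $\Delta_1,\ldots,\Delta_r$ be the norms
  of the increments of $F(x)-F(x')$ along indices $0\le q_0<\cdots<q_r$.
  Lemma~\ref{lem:cont} and Minkowski's inequality give
  \[
    \sum_i\Delta_i^{1/\beta}\le2(2B)^{1/\beta},\qquad
    \max_i\Delta_i^{1/\beta}\le2(2B)^{1/\beta}\|x-x'\|.
  \]
  The product of these two bounds is a bound for $\sum_i\Delta_i^p$.
  Together with the lower estimate in Lemma~\ref{lem:cont} we get
  \[
    \tfrac A4\|x-x'\|\le\|F(x)-F(x')\|_V\le2B(4\|x-x'\|)^{\beta/2}.
  \]
  Since $F(0)=0$ and $y_n(x)\to0$, the map $F$ takes values in $V_0$.
  If $x\in P_j(B_{c_0})$, then $y_n(x)=0$ for $n>j$, so $F(P_j(B_{c_0}))$
  spans a finite dimensional space. This completes the induction.
\end{proof}

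Our last result is linear. Recall that the \emph{Lipschitz-free space}
$\mathcal F(M)$ over a metric space $M$ with base point $o$ is the closed
linear span of the evaluations $\delta(x)$ in the dual of the space of
Lipschitz functions vanishing at $o$. A Lipschitz map from $M$ into a
Banach space which vanishes at $o$ induces a linear operator on
$\mathcal F(M)$ whose norm is the Lipschitz constant. Kalton \cite{K04}
showed that $\mathcal F(M)$ has the Radon--Nikod\'ym property when $M$ is
uniformly discrete. For separable $M$ we can strengthen this.

\begin{thm}\label{thm:free}
  If $M$ is separable and uniformly discrete, then $\mathcal F(M)$ is
  isomorphic to a subspace of a separable dual space.
\end{thm}

\begin{proof}
  The space $M$ is countable and $\lceil d\rceil$ is bi-Lipschitz
  equivalent to $d$, so we may assume that the distances are integers.
  By \cite[Proposition~4.3]{K04}, $\mathcal F(M)$ is isomorphic to a
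  subspace of the $\ell_1$-sum of the free spaces over the balls with
  centre $o$ and radius $2^j$, $j\in\mathbb Z$. A countable $\ell_1$-sum of
  separable duals is a separable dual. It is therefore enough to show that
  for bounded $M$ the space $\mathcal F(M)$ is $2$-isomorphic to a subspace
  of a separable dual.

  Take $(t_n)$ and $\rho$ from the proof of Proposition~\ref{prop:base},
  with $v_1=o$. Let $Z$ be the free space over the metric quotient of
  $(M\times I,\rho)$, with base point $(o,0)$. The spaces
  \[
    E_n=\linspan\{\delta(x,t_j(x)):x\in M,\ 1\le j\le n\}\subset Z
  \]
  are finite dimensional. Form $V$ with $p=2$. The sequences
  $f(x)=(\delta(x,t_n(x)))_{n\ge1}$ change at most $R$ times, so they form
  a bounded subset of $V$. For small $\eta>0$ the map $f$ is therefore
  $1$-Lipschitz for the equivalent dual norm
  $|v|=\max(\sup_n\|v_n\|,\eta\|v\|_{V_0^{**}})$. As $f(o)=0$, it induces
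  an operator $U:\mathcal F(M)\to(V,|\cdot|)$ of norm at most one.

  The operator $Lv=\lim v_n$ also has norm at most one, and
  $LU\delta(x)=\delta(x,0)$. By \eqref{eq:rho}, a $1$-Lipschitz function on
  $M$ is $2$-Lipschitz on $(M\times\{0\},\rho)$, and it extends to
  $(M\times I,\rho)$ with the same constant. Hence
  $|U\mu|\ge\|LU\mu\|\ge\frac12\|\mu\|$ for all $\mu\in\mathcal F(M)$.
\end{proof}

\end{document}
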